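\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title{Convergent densities of covering codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, over any finite field and for any fixed radius, the density of a smallest covering code converges as the length tends to infinity. For binary codes of radius two the limit is $1$. This settles the binary radius two case of the conjecture that asymptotically perfect coverings exist in all lengths.
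\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

A long-standing conjecture asserts that, for every fixed radius $R$, the Hamming space of length $n$ can be covered by balls of radius $R$ with density tending to $1$ as $n\to\infty$; see~\cite[Chapter 12]{CHLL} and~\cite{KSV}. Kabatyanskii and Panchenko~\cite{KP} proved this for $R=1$ over finite fields. For binary codes of radius two, Struik~\cite{Struik} reached density $1+o(1)$ along a sparse sequence of lengths. To our knowledge, no case of the conjecture with $R\ge2$ has been settled, and the optimal density was not known to converge in any such case.

We show that the optimal density converges for every radius and every finite field (Theorem~\ref{THM:CONV}). We then prove the conjecture for binary codes of radius two: the smallest such code has $(1+o(1))\cdot2^{n+1}/n^2$ words (Theorem~\ref{THM:TWO}). For large radius, we improve the bound of Krivelevich, Sudakov and Vu~\cite{KSV} by a factor of $e$, and obtain a bound of the same order for binary linear codes. The conjecture remains open for $R\ge3$, and for $R=2$ over larger alphabets.

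The plan of the proof comes from the work of B\'erczi, Borb\'enyi, Lov\'asz and T\'oth~\cite{BBLT} on limits of matroids. They combine rank preserving embeddings with \emph{stretch embeddings}, which multiply the rank, to show that whatever can be achieved at one size can almost be achieved at all much larger sizes; convergence follows. For codes, the first kind of embedding is the addition of dummy coordinates. Our main task is to supply the second kind, for \emph{every} large stretch factor.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Definitions}

Throughout, $q$ is a prime power, $\F=\F_q$, and $R$ is a positive integer. The elements of $\F^n$ are called \emph{words}, and its subsets are called \emph{codes}. We write $e_j$ for the $j$th unit vector and $\Sigma(x)$ for the sum of the coordinates of a word $x$. A ball of radius $R$ in the Hamming distance has size
\[
V(n)=\sum_{i=0}^R\binom ni(q-1)^i=(1+o(1))\cdot\frac{((q-1)n)^R}{R!}\qquad(n\to\infty).
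\]
A word is \emph{covered} by a code $C\subseteq\F^n$ if it is at distance at most $R$ from some element of $C$, and $C$ is a \emph{covering} if it covers all words. The \emph{density} of $C$ is $|C|\cdot V(n)/q^n$.

Let $K_q(n,R)$ be the minimum size of a covering in $\F^n$, and let $D_q(n,R)$ be the maximum number of pairwise disjoint coverings. We set
\[
\mu_q(n,R)=\frac{K_q(n,R)\cdot V(n)}{q^n}\qquad\text{and}\qquad\nu_q(n,R)=\frac{V(n)}{D_q(n,R)}.
\]
When $q$ and $R$ are clear, we write $K(n)$, $D(n)$, $\mu(n)$ and $\nu(n)$. The volume bound and the inequality $K(n)\cdot D(n)\le q^n$ give
\begin{equation}\label{EQ:BASIC}
1\le\mu(n)\le\nu(n).
\end{equation}
In this notation, the conjecture says that $\mu_q(n,R)\to1$ as $n\to\infty$.

\subsection{Codes and primes}

\paragraph{Padding.} If $C\subseteq\F^n$ is a covering, then so is $C\times\F\subseteq\F^{n+1}$. This operation preserves disjointness and linearity. In particular, $K(n)/q^n$ is nonincreasing and $D(n)$ is nondecreasing in $n$.

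\paragraph{Hamming and Preparata codes.} For every $m\ge2$, the binary Hamming code of length $2^m-1$ is a covering of radius $1$ that contains a $2^{-m}$ fraction of all words. For every even $m\ge4$, the Preparata code~\cite{Prep} is a binary code of length $2^m-1$ and minimum distance $5$ that contains a $2^{1-2m}$ fraction of all words. Its balls of radius $2$ are disjoint and have $2^{2m-1}-2^{m-1}+1$ elements each. Hence, for $R=2$, it leaves at most a $2^{-m}$ fraction of the words uncovered.

\paragraph{Primes.} By a theorem of Ingham~\cite{Ingham}, the interval $[x-x^{2/3},x]$ contains a prime for every sufficiently large real $x$.

\subsection{Almost decreasing sequences}

We need only the following numerical counterpart of~\cite[Lemma 2.1]{BBLT}.

\begin{lem}\label{LEM:ALMOST}
Let $(a_n)$, $(b_n)$ and $(\gamma_n)$ be sequences of positive reals with $a_n\le b_n$ and $\gamma_n\to1$. Suppose that $\limsup_n b_n\le\gamma_ka_k$ for every $k$. Then $(a_n)$ and $(b_n)$ both converge to $\inf_k\gamma_ka_k$.
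\end{lem}

\begin{proof}
We have
\[
\limsup_n a_n\le\limsup_n b_n\le\inf_k\gamma_ka_k\le\liminf_k\gamma_ka_k=\liminf_n a_n\le\liminf_n b_n,
\]
so all of these numbers are equal.
\end{proof}

\section{Stretching codes}
\label{sec:stretch}

\subsection{Rainbow colorings}
\label{sec:rainbow}

We will replace each coordinate of a code by a block of $L$ coordinates. The following notion measures how much information can be written into a block by changing one of its entries. A map $c$ from $\F^L$ to a finite set $S$ is a \emph{rainbow coloring} if
\[
\{c(x+\delta e_j)\colon j\in[L]\}=S\qquad\text{for all $x\in\F^L$ and all $\delta\in\F\setminus\{0\}$}.
\]
Let $P(L)$ be the largest possible size of $S$. Then $P(1)=1$ and $P(L)\le L$, and $P$ is nondecreasing, since extra coordinates can be ignored. Merging colors keeps a coloring rainbow, so any nonempty set with at most $P(L)$ elements can serve as $S$.

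The next two lemmas adapt the argument of~\cite{KP} for radius one. For the closely related problem of partitioning the space into coverings of radius one, see \"Osterg\aa rd~\cite{Ost}.

\begin{lem}\label{LEM:PRODUCT}
Let $L$ and $r$ be positive integers.
\begin{enumerate}[label=(\alph*)]\itemsep0em
\item We have $P(qL)\ge q\cdot P(L)$. In particular, $P(q^m)=q^m$ for all $m\ge0$.\label{it:a}
\item If $p\le P(L)$ is a prime, then $P\bigl(L\cdot\frac{p^r-1}{p-1}\bigr)\ge p^r$.\label{it:b}
\end{enumerate}
\end{lem}

\begin{proof}
For~\ref{it:a}, let $c\colon\F^L\to\Z/P(L)\Z$ be a rainbow coloring. Split a word $x\in\F^{qL}$ into blocks $x_\alpha\in\F^L$ indexed by $\alpha\in\F$, and give it the color
\[
\Bigl(\sum_{\alpha\in\F}\alpha\cdot\Sigma(x_\alpha),\ \sum_{\alpha\in\F}c(x_\alpha)\Bigr).
\]
Fix $\delta\ne0$. Adding $\delta$ to a coordinate of the block $x_\alpha$ changes the first entry by $\alpha\delta$. So the choice of the block gives the first entry any prescribed value. Since $c$ is rainbow, the choice of the coordinate within this block gives the second entry any prescribed value.

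For~\ref{it:b}, let $c\colon\F^L\to\F_p$ be a rainbow coloring. Set $h=(p^r-1)/(p-1)$, and let $v_1,\dots,v_h$ be generators of the one-dimensional subspaces of $\F_p^r$. Give the word $(x_1,\dots,x_h)\in(\F^L)^h$ the color $\sum_ic(x_i)v_i\in\F_p^r$. Every desired change of color has the form $\lambda v_i$ with $\lambda\in\F_p$, possibly zero. It is achieved by adding $\delta$ to a coordinate $j$ of $x_i$ for which $c(x_i+\delta e_j)=c(x_i)+\lambda$.
\end{proof}

\begin{lem}\label{LEM:RAINBOW}
For every sufficiently large $L$, there is a prime $Q$ such that
\[
\Bigl(1-O\Bigl(\frac{\ln\ln L}{\ln L}\Bigr)\Bigr)\cdot L\le Q\le P(L),
\]
where the implied constant depends only on $q$.
\end{lem}

\begin{proof}
Set $\eps=16\ln q\cdot\ln\ln L/\ln L$, and let $M=q^m$ be the least power of $q$ with $M\ge\eps^{-3}$. Since $M^{2/3}\le\eps M$, there is a prime $p=\theta M$ with $1-2\eps\le\theta\le1-\eps$. Note that $p\le M=P(M)$ and $p-1\ge(1-3\eps)M$.

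Let $T=(1-3\eps)L$. Let $a$ be the least integer with $q^a>T$, and let $r$ be the least positive integer with $q^a\theta^r\le T$. Then $q^a\theta^{r-1}>T$, so the number $Q_0=q^a\theta^r=q^{a-mr}p^r$ satisfies
\begin{equation}\label{EQ:Q0}
(1-5\eps)L\le\theta T<Q_0\le T.
\end{equation}

We check that $a\ge mr$. From $\theta^{r-1}>T/q^a\ge1/q$ and $\theta\le e^{-\eps}$, we get $r<1+\ln q/\eps\le2\ln q/\eps$. From $q^{m-1}<\eps^{-3}\le(\ln L)^3$, we get $m\le4\ln\ln L/\ln q$. Hence
\[
mr\le\frac{8\ln\ln L}{\eps}=\frac{\ln L}{2\ln q}\le\frac{\ln T}{\ln q}<a.
\]
Starting from length $M$, apply Lemma~\ref{LEM:PRODUCT}\ref{it:b} once and Lemma~\ref{LEM:PRODUCT}\ref{it:a} $a-mr$ times. We obtain a rainbow coloring with $Q_0$ colors in length
\[
q^{a-mr}\cdot M\cdot\frac{p^r-1}{p-1}\le\frac{Q_0\cdot M}{p-1}\le\frac{T}{1-3\eps}=L.
\]
Thus $P(L)\ge Q_0$. Finally, choose a prime $Q\in[Q_0-Q_0^{2/3},Q_0]$. As $Q_0^{2/3}\le L^{2/3}\le\eps L$, it follows from~\eqref{EQ:Q0} that $Q\ge(1-6\eps)L$.
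\end{proof}

\subsection{The stretch of a covering}
\label{sec:construction}

The construction below divides the work between two codes. A short covering decides in which blocks a word is changed, and a Reed--Solomon syndrome decides where it is changed inside those blocks. When $L$ is a power of $q$ and the coloring is linear, this is a form of the concatenating constructions of Blokhuis and Lam~\cite{BL} and Davydov~\cite{Dav}. The point here is that any rainbow coloring works, and that its colors may form a field whose characteristic is unrelated to $q$.

\begin{lem}\label{LEM:STRETCH}
Let $C\subseteq\F^k$ be a covering, let $Q$ be a prime power with $k+R\le Q\le P(L)$, and set $N=(k+R)L$. Then
\begin{enumerate}[label=(\alph*)]\itemsep0em
\item $K(N)/q^N\le|C|/(q^k\cdot Q^R)$, and\label{it:size}
\item $D(N)\ge q^k\cdot\lfloor Q^R/|C|\rfloor$.\label{it:many}
\end{enumerate}
\end{lem}

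\begin{proof}
Fix a rainbow coloring $c\colon\F^L\to\F_Q$ and distinct elements $\alpha_1,\dots,\alpha_{k+R}\in\F_Q$. Any $R$ of the Vandermonde vectors $h_i=(1,\alpha_i,\dots,\alpha_i^{R-1})$ form a basis of $\F_Q^R$. Split each word $x\in\F^N$ into blocks $x_1,\dots,x_{k+R}\in\F^L$, and define
\[
\pi(x)=\bigl(\Sigma(x_1),\dots,\Sigma(x_k)\bigr)\in\F^k,\qquad\sigma(x)=\sum_{i=1}^{k+R}c(x_i)\,h_i\in\F_Q^R.
\]
The last $R$ blocks do not affect $\pi(x)$; we call them \emph{spare}.

\begin{cl}\label{CL:COVER}
For every covering $B\subseteq\F^k$ and every map $g\colon B\to\F_Q^R$, the code
\[
X(B,g)=\{x\in\F^N\colon\pi(x)\in B,\ \sigma(x)=g(\pi(x))\}
\]
is a covering.
\end{cl}

\begin{proof}[Proof of claim]
Let $x\in\F^N$, and choose $z\in B$ at distance at most $R$ from $\pi(x)$. Let $I\subseteq[k]$ be the set of positions where $z$ and $\pi(x)$ differ. Extend $I$ to a set $J$ of size exactly $R$ by adding indices of spare blocks. Put $\delta_i=z_i-\Sigma(x_i)$ for $i\in I$, and $\delta_i=1$ for $i\in J\setminus I$. All of these elements are nonzero.

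Since $(h_i\colon i\in J)$ is a basis, we can write
\[
g(z)-\sigma(x)=\sum_{i\in J}\lambda_ih_i\qquad\text{with }\lambda_i\in\F_Q.
\]
For each $i\in J$, the rainbow property gives a coordinate $j$ with $c(x_i+\delta_ie_j)=c(x_i)+\lambda_i$; we replace $x_i$ by $x_i+\delta_ie_j$. The resulting word $y$ is at distance $R$ from $x$, and satisfies $\pi(y)=z$ and $\sigma(y)=g(z)$.
\end{proof}

The map $\pi$ is linear and surjective, so $\pi^{-1}(C)$ has $|C|\cdot q^{N-k}$ elements. This set is partitioned into the $Q^R$ coverings $X(C,g)$ with $g$ constant. The smallest of them proves~\ref{it:size}.

For~\ref{it:many}, let $t=\lfloor Q^R/|C|\rfloor$, and fix an injective map $\iota\colon C\times[t]\to\F_Q^R$. For $v\in\F^k$ and $\ell\in[t]$, define $g_{v,\ell}$ on the covering $C+v$ by $g_{v,\ell}(z)=\iota(z-v,\ell)$. If $x\in X(C+v,g_{v,\ell})$, then $\sigma(x)$ determines both $\pi(x)-v$ and $\ell$, and hence $x$ determines the pair $(v,\ell)$. So these $q^k\cdot t$ coverings are pairwise disjoint.
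\end{proof}

\section{Convergence of the optimal density}
\label{sec:convergence}

We begin with an example showing that convergence can fail for a natural class of coverings.

\begin{ex}\label{EXA:LINEAR}
Let $q=2$ and $R=1$. A linear covering of length $n$ and codimension $r$ has density $(n+1)/2^r$, so $2^r\le n+1$. Padded Hamming codes attain the largest such $r$. Hence every number in $[1,2]$ is a limit point of the optimal density of \emph{linear} coverings.
\end{ex}

Without the linearity constraint, no such oscillation occurs.

\begin{thm}\label{THM:CONV}
For every prime power $q$ and every $R\ge1$, the sequences $\mu_q(n,R)$ and $\nu_q(n,R)$ converge as $n\to\infty$. Their common limit is
\begin{equation}\label{EQ:LIMIT}
\mu_q^\infty(R)=\inf_{k\ge1}\ \frac{K_q(k,R)}{q^k}\cdot\frac{((q-1)(k+R))^R}{R!}.
\end{equation}
\end{thm}

The statement about $\nu_q(n,R)$ means that $\F^n$ can be partitioned into coverings whose average size is asymptotically optimal.

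\begin{proof}
Set
\[
\gamma_k=\frac{((q-1)(k+R))^R}{R!\cdot V(k)}.
\]
Then $\gamma_k\to1$, and the $k$th term of the infimum in~\eqref{EQ:LIMIT} is $\gamma_k\cdot\mu(k)$.

Fix $k$ and a covering $C\subseteq\F^k$ of size $K(k)$. For large $n$, let $L=\lfloor n/(k+R)\rfloor$, and let $Q$ be the prime provided by Lemma~\ref{LEM:RAINBOW}. Then $Q=(1-o(1))\cdot n/(k+R)$, and in particular $Q\ge k+R$. Padding and Lemma~\ref{LEM:STRETCH}\ref{it:many} give
\[
D(n)\ge D((k+R)L)\ge(1-o(1))\cdot\frac{q^k}{K(k)}\cdot\Bigl(\frac{n}{k+R}\Bigr)^R.
\]
Comparing this with the asymptotic formula for $V(n)$, we get $\limsup_n\nu(n)\le\gamma_k\cdot\mu(k)$. By~\eqref{EQ:BASIC}, Lemma~\ref{LEM:ALMOST} applies with $a_n=\mu(n)$ and $b_n=\nu(n)$, and the theorem follows.
\end{proof}

Thus a density bound along any infinite sequence of lengths holds asymptotically in all lengths. Even a single code gives a bound.

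\begin{ex}\label{EXA:GOLAY}
The binary Golay code shows that $K_2(23,3)\le2^{12}$. Taking $k=23$ in~\eqref{EQ:LIMIT}, we get $\mu_2^\infty(3)\le26^3/(6\cdot2^{11})<1.431$.
\end{ex}

It is also enough to cover almost all words. To see this, we repair a partial covering in the same way as~\cite{KSV}.

\begin{lem}\label{LEM:PATCH}
If $C\subseteq\F^k$ leaves at most a fraction $u$ of the words uncovered, then for every $f\ge1$,
\[
\frac{K(k+f)}{q^{k+f}}\le\frac{|C|}{q^k}+u\cdot\frac{K(f)}{q^f}.
\]
\end{lem}

\begin{proof}
Let $U\subseteq\F^k$ be the set of uncovered words, and let $C'\subseteq\F^f$ be a smallest covering. A word $(x,y)\in\F^k\times\F^f$ is covered by $C\times\F^f$ if $x\notin U$, and by $U\times C'$ if $x\in U$.
\end{proof}

\begin{cor}\label{COR:PARTIAL}
Let $C_i\subseteq\F^{k_i}$ be codes with $k_i\to\infty$. If their densities tend to $\tau$ and the fractions of words they leave uncovered tend to $0$, then $\mu_q^\infty(R)\le\tau$. In particular, if there are codes of minimum distance at least $2R+1$ whose lengths tend to infinity and whose densities tend to $1$, then $\mu_q^\infty(R)=1$.
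\end{cor}

\begin{proof}
Let $\tau_i$ be the density of $C_i$, and let $u_i$ be its uncovered fraction. Fix $\eps>0$ and set $f_i=\lceil\eps k_i\rceil$. By Lemma~\ref{LEM:PATCH},
\[
\mu(k_i+f_i)\le\frac{V(k_i+f_i)}{V(k_i)}\cdot\tau_i+u_i\cdot\frac{V(k_i+f_i)}{V(f_i)}\cdot\mu(f_i).
\]
By Theorem~\ref{THM:CONV}, the left-hand side tends to $\mu_q^\infty(R)$ and $\mu(f_i)$ is bounded. The right-hand side therefore tends to $(1+\eps)^R\tau$, and we let $\eps\to0$. For the last assertion, note that the balls are disjoint, so $u_i=1-\tau_i$.
\end{proof}

\begin{prob}
Does Theorem~\ref{THM:CONV} hold for alphabets whose size is not a prime power?
\end{prob}

\section{The value of the limit}
\label{sec:value}

\subsection{Radius two}
\label{sec:two}

Theorem~\ref{THM:CONV} together with Struik's codes~\cite{Struik} already gives $\mu_2^\infty(2)=1$. So does Corollary~\ref{COR:PARTIAL}, applied to the Preparata codes. We follow the second route, which also yields an explicit error term.

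\begin{thm}\label{THM:TWO}
As $n\to\infty$ through all positive integers,
\[
K_2(n,2)=\Bigl(1+O\Bigl(\frac{\ln\ln n}{\ln n}\Bigr)\Bigr)\cdot\frac{2^{n+1}}{n^2}.
\]
Furthermore, $\{0,1\}^n$ can be partitioned into $(1-o(1))\cdot n^2/2$ coverings of radius two.
\end{thm}

\begin{proof}
Let $q=R=2$. Then $V(n)=(n^2+n+2)/2$, which lies between $n^2/2$ and $(n+1)^2/2$. By~\eqref{EQ:BASIC}, the first assertion follows once we show that $\mu(n)\le1+O(\ln\ln n/\ln n)$.

We first construct a short covering. Let $t$ be the least positive integer with $4^t\ge\ln n$. The Preparata code of length $2^{6t}-1$ contains a $2^{1-12t}$ fraction of the words, and leaves at most a $2^{-6t}$ fraction uncovered. The product of two Hamming codes of length $2^{4t}-1$ is a covering of radius two, so $K(f)/2^f\le2^{-8t}$ for $f=2^{4t+1}-2$. With $k=2^{6t}-1+f$, Lemma~\ref{LEM:PATCH} gives
\[
\frac{K(k)}{2^k}\le2^{1-12t}+2^{-14t}=2^{1-12t}\cdot(1+2^{-2t-1}).
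\]
Since $k+2\le2^{6t}\cdot(1+2^{1-2t})$, it follows that
\begin{equation}\label{EQ:SHORT}
\frac{K(k)}{2^k}\cdot\frac{(k+2)^2}{2}\le(1+2^{-2t-1})(1+2^{1-2t})^2=1+O\Bigl(\frac1{\ln n}\Bigr).
\end{equation}

Now we stretch this covering. Let $L=\lfloor n/(k+2)\rfloor$, so that $n+1\le(k+2)(L+1)$. As $k=O((\ln n)^3)$, we have $\ln L=(1-o(1))\ln n$. Hence the prime $Q$ of Lemma~\ref{LEM:RAINBOW} satisfies
\[
\frac{L+1}{Q}=1+O\Bigl(\frac{\ln\ln n}{\ln n}\Bigr),
\]
and $Q\ge k+2$ if $n$ is large. By padding, Lemma~\ref{LEM:STRETCH}\ref{it:size} and~\eqref{EQ:SHORT},
\[
\mu(n)\le\frac{(n+1)^2}{2}\cdot\frac{K(k)}{2^k\cdot Q^2}\le\frac{K(k)}{2^k}\cdot\frac{(k+2)^2}{2}\cdot\Bigl(\frac{L+1}{Q}\Bigr)^2=1+O\Bigl(\frac{\ln\ln n}{\ln n}\Bigr).
\]
This proves the first assertion.

In particular $\mu_2^\infty(2)=1$, so $\nu(n)\to1$ by Theorem~\ref{THM:CONV}. That is, there are $(1-o(1))\cdot n^2/2$ pairwise disjoint coverings. Adding the unused words to one of them gives the required partition.
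\end{proof}

\begin{prob}
Is $\mu_2^\infty(3)=1$? By Corollary~\ref{COR:PARTIAL}, it would be enough to find, in any one unbounded sequence of lengths, codes of density $1+o(1)$ that cover almost all words.
\end{prob}

\subsection{Large radius}
\label{sec:large}

Krivelevich, Sudakov and Vu~\cite{KSV} proved that $\limsup_n\mu_2(n,R)\le(e+o(1))R\ln R$, where the $o(1)$ term refers to $R\to\infty$. Stretching a random covering of suitable length removes the factor $e$.

\begin{thm}\label{THM:LARGE}
For every prime power $q$ and every $R\ge3$,
\[
\mu_q^\infty(R)\le R\ln R+R\ln\ln R+O(R),
\]
where the implied constant depends only on $q$.
\end{thm}

\begin{proof}
Let $k=\lceil R^2\ln R\rceil+R$. We use the standard estimates
\begin{equation}\label{EQ:VOLUME}
\frac{((q-1)(k-R))^R}{R!}\le V(k)\le\Bigl(\frac{e(q-1)k}{R}\Bigr)^R.
\end{equation}
Select each word of $\F^k$ independently with probability $\ln V(k)/V(k)$. Each word stays uncovered with probability at most $1/V(k)$. Adding the uncovered words, we get a covering of expected density at most $1+\ln V(k)$. By the upper bound in~\eqref{EQ:VOLUME},
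\[
\mu(k)\le1+\ln V(k)\le R\ln R+R\ln\ln R+O(R).
\]
By the lower bound in~\eqref{EQ:VOLUME}, the factor $\gamma_k$ from the proof of Theorem~\ref{THM:CONV} satisfies
\[
\gamma_k\le\Bigl(\frac{k+R}{k-R}\Bigr)^R\le\exp\Bigl(\frac{2R^2}{k-R}\Bigr)\le e^{2/\ln R}=1+O\Bigl(\frac1{\ln R}\Bigr).
\]
Since $\mu_q^\infty(R)\le\gamma_k\cdot\mu(k)$, the theorem follows.
\end{proof}

\subsection{Linear codes}
\label{sec:linear}

By Example~\ref{EXA:LINEAR}, the optimal density of linear coverings need not converge. Its growth with $R$ is the subject of~\cite[Problem 40]{Green}. Direct sums of Hamming codes give density $R^R/R!+o(1)$ in suitable lengths, which is exponential in $R$. We show that the order $R\ln R$ can be reached in all large lengths. The short covering comes from the greedy argument of Cohen~\cite{Cohen}, which we recall.

\begin{lem}\label{LEM:GREEDY}
Let $q=2$ and $k\ge2$. Then $\F_2^k$ has a linear covering of density at most $2\ln V(k)$.
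\end{lem}

\begin{proof}
Write $V=V(k)$, and note that $V\ge3$. Let $C_0=\{0\}$. Given a linear code $C_j$, let $U_j$ be its set of uncovered words, and set $u_j=|U_j|/2^k$. If $u_j=0$, we stop. Otherwise, the average of $|U_j\cap(U_j+v)|/2^k$ over $v\in\F_2^k$ is $u_j^2$, so we can choose $v$ for which $C_{j+1}=C_j\cup(C_j+v)$ satisfies $u_{j+1}\le u_j^2<u_j$. Thus, as long as the process runs,
\[
|C_j|=2^j\qquad\text{and}\qquad u_j\le(1-V/2^k)^{2^j}\le\exp(-2^{j-k}V).
\]
Let $j$ be the least integer with $2^{j-k}V\ge\ln V$. Then $j\ge1$ and $2^{j-k}V<2\ln V$, so it suffices to show that the process stops at $C_j$ or earlier. If not, then $0<u_j\le1/V$. But $U_j$ is a union of cosets of $C_j$, so $u_j\ge2^{j-k}\ge\ln V/V>1/V$, a contradiction.
\end{proof}

\begin{thm}\label{THM:LINEAR}
For every $R\ge3$ and every sufficiently large $n$, there is a binary linear covering of length $n$ and radius $R$ with density at most
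\[
2R\ln R+2R\ln\ln R+O(R),
\]
where the implied constant is absolute.
\end{thm}

\begin{proof}
Let $k_0=\lceil R^2\ln R\rceil+R$. Choose $L$ to be a power of $2$ with $k_0+R\le n/L<2(k_0+R)$, and set $k=\lfloor n/L\rfloor-R$. Then
\[
k_0\le k<2k_0+R\qquad\text{and}\qquad(k+R)L\le n<(k+R+1)L.
\]
Let $C\subseteq\F_2^k$ be the covering given by Lemma~\ref{LEM:GREEDY}.

We use the construction of Lemma~\ref{LEM:STRETCH} with $Q=L$, which is at least $k+R$ for large $n$. Index the coordinates of a block by the elements of $\F_L$, and color a block by the sum of the indices of its nonzero coordinates. This coloring is rainbow and $\F_2$-linear, so both $\pi$ and $\sigma$ are $\F_2$-linear. Hence $X(C,0)$ is a linear covering. The $L^R$ sets $X(C,g)$ with $g$ constant are nonempty by Claim~\ref{CL:COVER}, so they are the cosets of $X(C,0)$ in $\pi^{-1}(C)$. It follows that $X(C,0)$ contains a fraction $|C|/(2^kL^R)$ of all words.

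Pad this code to length $n$. By Lemma~\ref{LEM:GREEDY} and~\eqref{EQ:VOLUME}, its density is at most
\[
\frac{V(n)}{L^R}\cdot\frac{2\ln V(k)}{V(k)}\le(1+o(1))\cdot\Bigl(\frac{k+R+1}{k-R}\Bigr)^R\cdot2\ln V(k)\le(1+o(1))\cdot e^{3/\ln R}\cdot2\ln V(k),
\]
where the $o(1)$ term refers to $n\to\infty$. Since $k=O(R^2\ln R)$, the upper bound in~\eqref{EQ:VOLUME} gives $\ln V(k)\le R\ln R+R\ln\ln R+O(R)$, and the theorem follows.
\end{proof}

\begin{rem}
The last proof uses only stretch factors that are powers of $2$, so both of its ingredients are classical~\cite{Cohen,Dav}. It does not decide the question in~\cite[Problem 40]{Green}, which asks whether the lower limit of the optimal linear density tends to infinity with $R$.
\end{rem}

\end{document}
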